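\documentclass[10pt]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{\bf A Polynomial Quantum Advantage\\ for Locally Checkable Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A basic question in distributed computing is how much quantum communication
helps a network of bounded degree to satisfy a system of local constraints.
We exhibit a locally checkable labeling problem on graphs of maximum degree
three that a quantum network solves with certainty in two rounds, and for
which every classical randomized algorithm needs $\Omega(n^{1/3})$ rounds.
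The largest separation previously known to us was a factor of nearly
$\log\log n$. It follows that a problem may have finitely dependent solutions
and yet have polynomial classical complexity. The construction resembles a
mechanism from nonlinear filtering: observing the gradient of a field hides a
global symmetry, and conditioning on that gradient creates long-range order.

\medskip\noindent
{\footnotesize\textbf{Keywords:} locally checkable labelings; quantum
advantage; finite dependence; gauge transformations.}
\end{abstract}

\section{Introduction}

Consider a network of $n$ processors that exchange messages with their
neighbors in synchronous rounds. The network has bounded degree, and each
processor must choose one of finitely many labels so that every ball of a
fixed radius obeys a given rule. Such a task is called a \emph{locally
checkable labeling} problem, or LCL \cite{NS95}. Coloring and maximal matching
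are the standard examples. One may allow the processors to hold and exchange
qubits \cite{GKM09}, and it is a central question in this area how many rounds
can be saved in this way. In its sharpest form the question reads: \emph{if an
LCL has a quantum algorithm with a constant number of rounds, does it have a
classical algorithm with $O(\log^* n)$ rounds?} The allowance of $\log^* n$ is
the classical cost of breaking symmetry between neighbors \cite{Lin92}.

Without local checkability the answer is negative. Le Gall, Nishimura and
Rosmanis \cite{LNR19}, building on \cite{BCEEP07,BGK18}, found a task that
takes two quantum rounds and $\Omega(n)$ classical rounds, but verifying its
solutions requires a parity over a cycle of length of order $n$. For locally
checkable tasks, Balliu et al.\ \cite{BBC25} separated $O(1)$ quantum rounds
from $\Omega(\Delta)$ classical rounds in degree $\Delta$, which is no
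asymptotic gap when the degree is fixed. The first gap for an LCL appears in
\cite{BCD25}: $O(\log n)$ against $\Omega(\log n\,(\log\log n)^{0.99})$. We
know of no larger one. On rooted trees the question has an affirmative answer
\cite{ACD25}.

We will show that the answer is negative in general, and by a polynomial
margin. There is an LCL that takes two quantum rounds and $\Omega(n^{1/3})$
classical rounds. No promise on the input and no initial entanglement are
needed.

A related mechanism appears in the work of Rebeschini and van Handel on nonlinear
filtering \cite{RvH14}. They extended an example of Blackwell by observing a
field of independent signs through noisy products over neighboring sites. The
joint law is finitely dependent, but at low noise the conditional law has
long-range order. The cause is a global symmetry that the observations cannot
see, and it is exposed by a gauge transformation to the frame of the hidden
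field. Our construction resembles the noiseless form of this mechanism in two ways. First, our quantum
algorithm measures the gradient of a field in a product state, so that its
finitely dependent output obeys conservation laws at all scales. Second, our
hard inputs are functions of the gradient of another field, whose values lie
in a nonabelian group. In the frame of that field, the output of a classical
algorithm must be equivariant under the hidden symmetry. We arrange the
conservation laws so that no equivariant local output satisfies them.

\begin{rem}
The problem we use is the hidden linear function problem of Bravyi, Gosset and
K\"onig \cite{BGK18} with all long constraints deleted, and the quantum
algorithm is theirs. What is new is that the short constraints alone are
classically hard. The states that arise from our inputs are variants of the
three-dimensional cluster state of Raussendorf, Bravyi and Harrington
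\cite{RBH05}, whose measurement also produces long-range order.
\end{rem}

Section \ref{sec:setting} describes the models. In section \ref{sec:main} we
state the result and reduce it to a statement about finitely many inputs.
These inputs are constructed in section \ref{sec:frames}, where we show that a
fast classical algorithm would express a certain function of four variables as
a sum of functions of three. Section \ref{sec:obstr} rules this out. Some
consequences and remaining questions are collected in section \ref{sec:disc}.

\section{Locally checkable problems}
\label{sec:setting}

\subsection{Local algorithms}

An LCL consists of a degree bound, finite input and output alphabets, and a
list of allowed labeled balls of some fixed radius. Inputs may be placed on
nodes and on edges. An output is \emph{valid} if every ball is allowed.

In the randomized LOCAL model, each node starts with a distinct identifier,
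the number $n$, random bits, and the inputs on itself and on its edges.
Messages and local computation are unrestricted. An algorithm solves the
problem if its output is valid with probability at least $1-1/n$ on every
instance with $n$ nodes. The quantum LOCAL model is the same with quantum
memories and messages, starting from a product state.

Only one property of classical algorithms will matter. On a fixed graph, call
a map from inputs to outputs a \emph{$T$-local rule} if the output at each
node depends only on the inputs on the nodes within distance $T$ and on their
edges. Different nodes may use different functions. A $T$-round algorithm
becomes a $T$-local rule once the identifiers and random bits are fixed. Our
lower bound therefore persists if the nodes share their randomness and know
the graph in advance.

The following result is not used in our proofs, but it indicates how large a
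separation one can hope for.

\begin{thm}[\cite{BCD25}]
\label{thm:sqrt}
An LCL that is solvable in $T$ quantum rounds is solvable in
$\sqrt{nT}\,(\log n)^{O(1)}$ classical randomized rounds.
\end{thm}

The symmetry that we will exploit is contained in the next example.

\begin{ex}
\label{ex:grad}
Let $G$ be a finite group. Place a \emph{frame} $g_v\in G$ at each site of a
graph, and reveal only the gradient, that is, the elements $g_u^{-1}g_v$ for
neighboring $u,v$. For $G=\{-1,1\}$ and independent uniform frames, this is
the model of \cite[section 3]{RvH14} without noise. Replacing each $g_v$ by
$gg_v$ does not change the gradient. Suppose that site $v$ computes from the
gradient a vector $\hat z_v$ in a representation of $G$. Then the gauge
transformation $z_v:=g_v\hat z_v$ yields an \emph{equivariant} function of the
frames: the above replacement turns $z_v$ into $gz_v$.
\end{ex}

\subsection{Quadratic forms}

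We write $\Z_4=\Z/4\Z$, and regard $2s$ as an element of $\Z_4$ for $s\in\F$.
A \emph{quadratic form} on a finite-dimensional $\F$-vector space is a
$\Z_4$-valued function $\Phi$ such that
$$
  \Phi(u+u')=\Phi(u)+\Phi(u')+2B(u,u')
$$
for a symmetric $\F$-bilinear form $B$, called its \emph{polarization}. Taking
$u'=u$ shows that $\Phi(u)\equiv B(u,u)\bmod 2$. In coordinates
$u_i\in\{0,1\}$, the quadratic forms are exactly the functions
\begin{equation}
\label{eq:coord}
  \Phi(u)=\sum_i c_iu_i+2\sum_{i<j}B_{ij}u_iu_j,
  \qquad c_i\in\Z_4,\quad B_{ij}\in\F,
\end{equation}
and then $B_{ii}=c_i\bmod 2$. In particular, every symmetric bilinear form is
a polarization. A vector $k$ is \emph{radical} if $B(k,\cdot)=0$.

\section{A polynomial separation}
\label{sec:main}

\subsection{Model and results}

\begin{defn}
The problem $\Pi(\Delta,r)$ is posed on graphs of maximum degree $\Delta$. The
input consists of $c_i\in\Z_4$ at each node and $B_{ij}\in\F$ on each edge. It
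defines a quadratic form $\Phi$ by \eqref{eq:coord}, with $B_{ij}=0$ for
distinct nonadjacent nodes. The output is a bit $z_i$ at each node. It is
valid if
\begin{equation}
\label{eq:valid}
  \Phi(k)=2\,z\cdot k
\end{equation}
for every radical vector $k$ that is supported in a ball of radius $r$.
\end{defn}

Both the radical property and \eqref{eq:valid} can be read off from the
concentric ball of radius $r+1$. Thus $\Pi(\Delta,r)$ is an LCL.

\begin{thm}
\label{thm:main}
There are constants $r<\infty$ and $0<c<1$ such that the following hold.
\begin{enumerate}
\item A two-round quantum algorithm solves $\Pi(3,r)$ with probability one on
every instance.
\item For every $n$ and every classical randomized algorithm with $T$ rounds,
there is an instance of $\Pi(3,r)$ with $n$ nodes on which the output is valid
with probability at most
$$
  (1-c)^{\lfloor cn/(T+1)^3\rfloor}.
$$
\end{enumerate}
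In particular, $\Omega(n^{1/3})$ classical rounds are needed to attain any
fixed positive probability of success.
\end{thm}

\subsection{Proof of Theorem \ref{thm:main}: the quantum algorithm}

We recall the argument of \cite{BGK18}. Each node $i$ prepares a qubit $u_i$
in the state $(|0\rangle+|1\rangle)/\sqrt2$. For each neighbor $j$ with
$B_{ij}=1$, it copies $u_i$ in the computational basis to a fresh qubit and
sends that qubit to $j$. Node $j$ applies the phase $\mathrm{i}^{u_iu_j}$,
where $\mathrm{i}=\sqrt{-1}$, and returns the copy, which node $i$ uncomputes.
This happens in both directions, so the edge contributes $(-1)^{u_iu_j}$. Node
$i$ also applies the phase $\mathrm{i}^{c_iu_i}$. After two rounds the state
is proportional to $\sum_u\mathrm{i}^{\Phi(u)}|u\rangle$.

Each node now applies a Hadamard gate and measures. The amplitude of the
outcome $z$ is proportional to
$$
  \sum_u\mathrm{i}^{\Phi(u)}(-1)^{z\cdot u}.
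$$
If $k$ is radical, the substitution $u\mapsto u+k$ shows that this sum equals
itself times $\mathrm{i}^{\Phi(k)}(-1)^{z\cdot k}$. It therefore vanishes
unless \eqref{eq:valid} holds. \qed

\subsection{Proof of Theorem \ref{thm:main}: the classical lower bound}

The lower bound will be deduced from the following proposition, whose proof
occupies sections \ref{sec:frames} and \ref{sec:obstr}.

\begin{prop}
\label{prop:hard}
There are constants $\Delta_0$ and $N_0$ with the following property. For
every $T\ge0$ there are a graph of maximum degree at most $\Delta_0$ with at
most $114(4T+7)^3$ nodes, and a list of $N_0$ inputs on it, such that no
$T$-local rule solves $\Pi(\Delta_0,1)$ on all inputs in the list.
\end{prop}

We first reduce the degree to three. Replace a node $i$ with neighbors
$j_1,\dots,j_m$ by a path whose nodes carry the variables
$$
  u_{i,0},\ p_{i,1},\ u_{i,1},\ \dots,\ p_{i,m},\ u_{i,m}.
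$$
Attach the edge toward $j_l$, with its input, to $u_{i,l}$. Give the edges of
the path the input $1$, the node $u_{i,0}$ the input $c_i$, and its other
nodes the input $0$. Let $\Phi'$ be the resulting quadratic form. Define a
linear map $k\mapsto\iota k$ from old to new variables by
$$
  u_{i,l}=k_i,\qquad p_{i,l}=\sum_{l'\ge l}B_{ij_{l'}}k_{j_{l'}}.
$$
Then $\Phi'(\iota k)=\Phi(k)$. The polarization of $\Phi'$ applied to
$\iota k$ has coordinate zero at $p_{i,l}$ and at $u_{i,l}$ for $l\ge1$, and
coordinate $(Bk)_i$ at $u_{i,0}$. Hence $\iota k$ is radical whenever $k$ is.
If $k$ is supported in a ball of radius $1$, then $\iota k$ is supported in a
ball of radius $r:=3(2\Delta_0+1)$.

It follows that a valid output $z'$ for $\Pi(3,r)$ gives the valid output
$z=\iota^{\top}z'$ for $\Pi(\Delta_0,1)$. The bit $z_i$ is determined by the
inputs on the edges at $i$ and by $z'$ on the paths of $i$ and its neighbors.
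A $T$-local rule for $z'$ thus gives a $(T+1)$-local rule for $z$. Apply
Proposition \ref{prop:hard} with $T+1$. For a sufficiently small constant
$c<1/N_0$, we obtain a graph of maximum degree three with at most $(T+1)^3/c$
nodes, and $N_0$ inputs on it, such that every $T$-local rule for $\Pi(3,r)$
fails on one of them.

Take $\lfloor cn/(T+1)^3\rfloor$ disjoint copies of this graph, add isolated
nodes to reach $n$ nodes, and fix the identifiers. Choose the inputs of the
copies independently and uniformly from the list. Given the random bits of the
algorithm, the copies fail independently, each with probability at least $c$.
The bound in Theorem \ref{thm:main} therefore holds on average over the
inputs, and so it holds for some input. \qed

\section{Hidden frames}
\label{sec:frames}

In this section we associate an input to every field of frames on a cube, and
compute the conservation laws that a valid output must obey.

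\subsection{The symmetry group}
\label{sec:group}

Let $A=A_0\oplus R$ with $A_0=\F^4$ and $R=\F^2$, and let $A^*$ be the dual
space. Define
$$
  \beta(u,v)=u_1v_2+u_3v_4,\qquad
  \alpha(u,v)=\beta(u,v)+\beta(v,u),\qquad Q(u)=\beta(u,u).
$$
The form $\alpha$ is alternating. We write $\alpha u:=\alpha(u,\cdot)\in A^*$,
so that $\alpha u=0$ exactly when $u\in R$. Let $H$ be the group of all linear
automorphisms of $A$ that preserve $\alpha$. An element $h\in H$ acts on
functions and forms on $A$ by composition with $h^{-1}$. Our group of frames
is
$$
  G=\F\times H.
$$

For $h\in H$, the bilinear form $\beta+h\beta$ is symmetric. Choose a
quadratic form $q_h$ on $A$ with this polarization, taking $q_h=0$ when $h$ is
the identity. Given frames $g_i=(t_i,h_i)\in G$, put
$$
  \beta_i=h_i\beta,\qquad Q_i=h_iQ,\qquad
  q_{ij}=h_i\,q_{h_i^{-1}h_j},\qquad
  \lambda_{ij}=Q_i+Q_j,\qquad \tau_{ij}=t_i+t_j.
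$$
The function $\lambda_{ij}$ is linear. The form $q_{ij}$ has polarization
$\beta_i+\beta_j$, and consequently
\begin{equation}
\label{eq:qmod2}
  q_{ij}\equiv\lambda_{ij}\bmod 2.
\end{equation}
The form $q_{01}+q_{12}-q_{02}$ has polarization zero, so
\begin{equation}
\label{eq:mu}
  q_{01}+q_{12}-q_{02}=2\mu_{012}\quad\text{for a unique }\mu_{012}\in A^*.
\end{equation}
The function that will obstruct classical algorithms is
\begin{equation}
\label{eq:omega}
  \omega(g_0,g_1,g_2,g_3)
  =\tau_{01}\tau_{12}\lambda_{23}+\tau_{01}\mu_{123}\in A^*.
\end{equation}
It vanishes whenever two consecutive arguments are equal.

The factor $\F$ of $G$ acts trivially on $A$ and $A^*$. With this convention,
all quantities just defined are equivariant functions of the frames. We also
need the representation of $G$ on $V=A\oplus A^*$ given by
\begin{equation}
\label{eq:V}
  (t,h)(X,Y)=(hX,\ hY+t\,\alpha hX).
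\end{equation}
The following algebraic fact is proved in section \ref{sec:obstr}.

\begin{prop}
\label{prop:four}
There are no equivariant functions $F_0,\dots,F_3:G^4\to V$ such that $F_j$
does not depend on $g_j$ and $F_0+F_1+F_2+F_3=(0,\omega)$.
\end{prop}

\subsection{The inputs}
\label{sec:inputs}

Fix an integer $L\ge2$. We use the standard triangulation of $[-L,L]^3$. Its
tetrahedra are the sequences $\sigma=(v_0,v_1,v_2,v_3)$ of lattice points
whose three increments are the three coordinate vectors in some order. Let
$\varepsilon_\sigma=\pm1$ be the sign of that order. The vertices of every
simplex are listed increasingly. In a formula that concerns one simplex, a
subscript $i$ stands for its vertex $v_i$.

A $k$-cochain is a function on $k$-simplices. We use the coboundary
$(d\eta)_{0\cdots k+1}=\sum_j(-1)^j\eta_{0\cdots\hat\jmath\cdots k+1}$ and the
cup product
$(\eta\cup\zeta)_{0\cdots k+l}=\eta_{0\cdots k}\,\zeta_{k\cdots k+l}$, which
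satisfy $d(\eta\cup\zeta)=d\eta\cup\zeta+(-1)^k\eta\cup d\zeta$. Stokes'
formula states that
\begin{equation}
\label{eq:stokes}
  \sum_\sigma\varepsilon_\sigma(d\eta)_\sigma=0
\end{equation}
for every $2$-cochain $\eta$ that vanishes on the boundary of the cube.

Let a frame $g_v=(t_v,h_v)$ be given at every vertex. The quantities of
section \ref{sec:group} then become cochains, and $\tau=dt$. Write
$\tilde\tau\in\{0,1\}\subset\Z_4$ for the lift of $\tau$. Our variables are an
$A$-valued $1$-cochain $a$ and an $A^*$-valued $2$-cochain $b$. Define
\begin{gather*}
  J(a)_{012}=2\beta_0(a_{01},a_{12})+q_{01}(a_{12}),\qquad
  S(a)=\sum_\sigma\varepsilon_\sigma\,\tilde\tau_{01}\,J(a)_{123},\\
  \Phi(a,b)=S(a)+2\langle b,da\rangle,
\end{gather*}
where $\langle\cdot,\cdot\rangle$ is the pairing of $A^*$ with $A$, summed
over simplices. Each of these is a quadratic form.

To turn $\Phi$ into an input, we express each variable in the frame of the
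first vertex of its simplex:
$$
  a_{01}=h_0\hat a_{01},\qquad b_{012}=h_0\hat b_{012}.
$$
The network has one node for each binary coordinate of $(\hat a,\hat b)$. The
\emph{position} of a node is the first vertex of its simplex. A vertex comes
first in at most $7$ edges and $12$ triangles, so at most $6\cdot19=114$ nodes
share a position. Join two nodes if their positions are at
$\ell^\infty$-distance at most $2$. This graph does not depend on the frames.
It has at most $114(2L+1)^3$ nodes and degree at most
$\Delta_0:=114\cdot5^3$. The form $\Phi$ couples only variables that lie in a
common tetrahedron, so its coefficients in the coordinates $(\hat a,\hat b)$
are an input for $\Pi(\Delta_0,1)$. This input has two evident properties.
\begin{enumerate}
\item[(a)] The inputs at a node and on its edges depend only on the frames
within $\ell^\infty$-distance $1$ of its position.
\item[(b)] The input is unchanged if every $g_v$ is replaced by $gg_v$.
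\end{enumerate}

An output consists of vectors $\hat y_{01}\in A^*$ dual to $\hat a_{01}$ and
$\hat x_{012}\in A$ dual to $\hat b_{012}$. As in Example \ref{ex:grad}, we
pass to the hidden frame by setting
$$
  y_{01}=h_0\hat y_{01},\qquad x_{012}=h_0\hat x_{012}.
$$
The constraint \eqref{eq:valid} for a radical vector $(a,b)$ now reads
\begin{equation}
\label{eq:valid2}
  \Phi(a,b)=2\langle y,a\rangle+2\langle b,x\rangle.
\end{equation}

\begin{rem}
In the quantum algorithm, summing the amplitude over $b$ imposes $da=x$. The
output $x$ is therefore an observation of the gradient of $a$. Given $x$, the
field $a$ is determined up to the gauge transformations
$a\mapsto a+d\varphi$, and the output $y$ records how the phase
$\mathrm{i}^{S(a)}$ responds to them. Every gauge transformation is a sum of
local ones. This is why local checks will enforce global conservation laws.
\end{rem}

\subsection{Conservation laws}

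Let $\varphi$ be an $A$-valued $0$-cochain that vanishes on the boundary of
the cube. Define $b_\varphi$ by requiring, for all $A$-valued $2$-cochains
$x$, that
\begin{equation}
\label{eq:bphi}
  \langle b_\varphi,x\rangle=\sum_\sigma\tau_{01}
  \{\beta_1(\varphi_1,x_{123})+\beta_1(x_{123},\varphi_3)\}.
\end{equation}

\begin{lem}
\label{lem:gauge}
The vector $(d\varphi,b_\varphi)$ is radical, and
$\Phi(d\varphi,b_\varphi)=2\sum_\sigma\omega_\sigma(\varphi_3)$.
\end{lem}

\begin{proof}
The polarization of $J(\cdot)_{012}$ at the pair $(d\varphi,a)$ is
$$
  m_{012}=\beta_0(\varphi_0+\varphi_1,a_{12})
  +\beta_0(a_{01},\varphi_1+\varphi_2)
  +(\beta_0+\beta_1)(\varphi_1+\varphi_2,a_{12}).
$$
Put $\chi_{01}=\beta_0(\varphi_0,a_{01})+\beta_0(a_{01},\varphi_1)$. In
$m+d\chi$ the terms containing $\varphi_1$ cancel. Collecting the other terms
and using the symmetry of $\beta_0+\beta_1$, we find
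$$
  (m+d\chi)_{012}=\beta_0(\varphi_0,(da)_{012})+\beta_0((da)_{012},\varphi_2).
$$
The cochain $\tau\cup d\chi=d(\tau\cup\chi)$ sums to zero by
\eqref{eq:stokes}. The polarization of $S$ at $(d\varphi,a)$ is therefore
$\langle b_\varphi,da\rangle$. Hence the polarization of $\Phi$ at
$(d\varphi,b_\varphi)$ and $(a,b)$ is
$$
  \langle b_\varphi,da\rangle+\langle b_\varphi,da\rangle
  +\langle b,dd\varphi\rangle=0.
$$

As $dd\varphi=0$, it remains to evaluate $S(d\varphi)$. Expanding in $\Z_4$
gives
$$
  J(d\varphi)_{012}
  =2\beta_0(\varphi_0,\varphi_1)+2\beta_0(\varphi_0,\varphi_2)
  +2\beta_1(\varphi_1,\varphi_2)+2Q_0(\varphi_1)
  +q_{01}(\varphi_1)+q_{01}(\varphi_2).
$$
Put $\psi_{01}=2\beta_0(\varphi_0,\varphi_1)+2Q_1(\varphi_1)-q_{01}(\varphi_1)$.
By \eqref{eq:qmod2} and \eqref{eq:mu},
$$
  (J(d\varphi)-d\psi)_{012}
  =2\lambda_{01}(\varphi_1)+2q_{01}(\varphi_1)
  +(q_{01}+q_{12}-q_{02})(\varphi_2)=2\mu_{012}(\varphi_2).
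$$
Apply \eqref{eq:stokes} to $\tilde\tau\cup\psi$. Since
$(d\tilde\tau)_{012}=2\tau_{01}\tau_{12}$ and
$\psi_{23}\equiv\lambda_{23}(\varphi_3)\bmod 2$, we obtain
$$
  \sum_\sigma\varepsilon_\sigma\,\tilde\tau_{01}(d\psi)_{123}
  =\sum_\sigma\varepsilon_\sigma(d\tilde\tau)_{012}\,\psi_{23}
  =2\sum_\sigma\tau_{01}\tau_{12}\lambda_{23}(\varphi_3).
$$
The last two displays give $S(d\varphi)=2\sum_\sigma\omega_\sigma(\varphi_3)$.
\end{proof}

\begin{lem}
\label{lem:cons}
Every valid output for $\Pi(\Delta_0,1)$ satisfies $dx=0$ and
\begin{equation}
\label{eq:cons}
  \langle y,d\varphi\rangle+\langle b_\varphi,x\rangle
  =\sum_\sigma\omega_\sigma(\varphi_3)
\end{equation}
for all $\varphi$ that vanish on the boundary.
\end{lem}

\begin{proof}
Fix a tetrahedron $\sigma$ and $\xi\in A^*$. Let $b$ equal $\xi$ on the faces
of $\sigma$ and zero elsewhere. Then $\langle b,da\rangle=0$ for all $a$, so
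$(0,b)$ is radical. Its support is a clique of the network, and $\Phi(0,b)=0$.
Thus \eqref{eq:valid2} gives $\xi((dx)_\sigma)=0$.

If $\varphi$ is supported at one interior vertex, then $(d\varphi,b_\varphi)$
is supported in the tetrahedra containing that vertex, and the corresponding
nodes again form a clique. In this case \eqref{eq:cons} follows from Lemma
\ref{lem:gauge} and \eqref{eq:valid2}. The general case follows because
\eqref{eq:cons} is linear in $\varphi$.
\end{proof}

We next sum these constraints over the cube. Let $f$ be the indicator function
of the interior vertices. For an edge $e$ and a tetrahedron $\sigma$, define
elements of $V$ by
\begin{align*}
  W_e&=(f_0+f_1)\,(0,\,y_{01}),\\
  W_\sigma&=(f_2+f_3)\,(x_{012},\,t_0\,\alpha x_{012})
  +(f_1+f_3)\,(0,\,\tau_{01}\beta_1(\cdot,x_{123})).
\end{align*}
These vanish unless the simplex has a vertex on the boundary.

\begin{lem}
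\label{lem:flux}
Every valid output satisfies
$\sum_eW_e+\sum_\sigma W_\sigma=(0,\sum_\sigma\omega_\sigma)$.
\end{lem}

\begin{proof}
As $dx=0$, applying \eqref{eq:stokes} to $x\cup f$ and to
$t\cup\alpha x\cup f$ yields
\begin{equation}
\label{eq:parts}
  \sum_\sigma(f_2+f_3)\,x_{012}=0,\qquad
  \sum_\sigma f_3\,\tau_{01}\,\alpha x_{123}
  =\sum_\sigma(f_2+f_3)\,t_0\,\alpha x_{012}.
\end{equation}
The first identity is the first component of the claim. For the second
component, take $\varphi=fw$ with $w\in A$ in \eqref{eq:cons}. The expression
in braces in \eqref{eq:bphi} then equals
$$
  f_3\,\alpha(x_{123},w)+(f_1+f_3)\,\beta_1(w,x_{123}).
$$
By \eqref{eq:parts}, the left side of \eqref{eq:cons} is the second component
of $\sum_eW_e+\sum_\sigma W_\sigma$ evaluated at $w$. We have thus shown that
\begin{equation}
\label{eq:flux}
  \sum_eW_e+\sum_\sigma W_\sigma=\Big(0,\sum_\sigma f_3\,\omega_\sigma\Big).
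\end{equation}
Here and in the statement, the sum of $\omega_\sigma$ is understood to run
over the tetrahedra whose last vertex is interior.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hard}}

Take $L=2T+3$. Divide the vertices $v=(v^1,v^2,v^3)$ into four regions
$$
  U_0=\{v^1\le0\},\quad U_1=\{v^1>0,\ v^2\le0\},\quad
  U_2=\{v^1,v^2>0,\ v^3\le0\},\quad U_3=\{v^1,v^2,v^3>0\}.
$$
For each $(g_0,g_1,g_2,g_3)\in G^4$, give every vertex of $U_j$ the frame
$g_j$. This defines $N_0=|G|^4$ inputs on a graph with at most $114(4T+7)^3$
nodes.

Along the vertices of a tetrahedron, the index of the region is nondecreasing.
Exactly one tetrahedron meets all four regions, namely the one with vertices
$(0,0,0)$, $(1,0,0)$, $(1,1,0)$, $(1,1,1)$, and its last vertex is interior.
Every other tetrahedron has two equal consecutive frames, so $\omega$ vanishes
on it. The right side of \eqref{eq:flux} is therefore
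$(0,\omega(g_0,g_1,g_2,g_3))$.

Suppose that a $T$-local rule is valid on all these inputs. Each $W_e$ and
$W_\sigma$ is then a function on $G^4$. These functions are equivariant.
Indeed, multiply all frames on the left by $(t,h)$. By property (b),
$(\hat x,\hat y)$ is unchanged. Hence $x,y,\beta_1,t_0$ become
$hx,hy,h\beta_1,t_0+t$, while $\tau$ is unchanged, and so $W_e$ and $W_\sigma$
transform according to \eqref{eq:V}.

Now consider a term of \eqref{eq:flux} whose simplex has a boundary vertex
$v$. By property (a), the term depends only on frames within
$\ell^\infty$-distance $2T+2=L-1$ of $v$. If some coordinate $v^j$ equals $L$,
this neighborhood misses $U_{j-1}$. If some coordinate equals $-L$, it misses
$U_3$. Thus every term on the left of \eqref{eq:flux} is independent of at
least one of $g_0,\dots,g_3$. Grouping the terms accordingly contradicts
Proposition \ref{prop:four}. \qed

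\section{The obstruction}
\label{sec:obstr}

It remains to prove Proposition \ref{prop:four}. In this section, a
$k$-cochain of a group $\Gamma$ with values in a representation $U$ over $\F$
is an equivariant function $\Gamma^{k+1}\to U$. The coboundary and cup product
are given by the formulas of section \ref{sec:inputs}, and $H^k(\Gamma,U)$ is
the space of cocycles modulo coboundaries. Note that $\tau$ is a cocycle of
the group $\F$ and that $\lambda$ is a cocycle of $H$. So is $\mu$, since
$2\,d\mu=ddq=0$. Hence $(0,\omega)$ is a cocycle of $G$ with values in $V$.

\subsection{Sums of functions of three variables}

The first lemma is a case of the classical normalization theorem for
simplicial abelian groups \cite[section 8.3]{Wei94}. We give the short proof.

\begin{lem}
\label{lem:norm}
Let $\Omega:G^4\to V$ be a $3$-cocycle. If $\Omega=F_0+F_1+F_2+F_3$, where
$F_j$ is equivariant and does not depend on $g_j$, then $\Omega$ is a
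coboundary.
\end{lem}

\begin{proof}
For a $2$-cochain $\Theta$, let $\partial^j\Theta$ be the $3$-cochain obtained
by omitting the argument $g_j$, so that $d=\sum_j\partial^j$. Let $D_k$ be the
sum of the images of $\partial^0,\dots,\partial^k$, and let $D_{-1}=0$. We
have $F_3=\partial^3\Theta$ for some $\Theta$, and adding $d\Theta$ moves
$\Omega$ into $D_2$. It suffices to show that for $0\le k\le2$, a cocycle
$\Omega\in D_k$ can be moved into $D_{k-1}$ by adding a coboundary.

Let $\Theta(g_0,g_1,g_2)$ be the value of $\Omega$ on the sequence in which
$g_k$ is repeated. Then $\partial^k\Theta$ arises from $\Omega$ by
substituting $g_{k+1}$ for $g_k$. This substitution fixes functions that do
not depend on $g_k$, and it preserves $D_{k-1}$. Hence
$\Omega+\partial^k\Theta\in D_{k-1}$.

Next evaluate $d\Omega=0$ on the sequence $(g_0,\dots,g_3)$ with $g_k$
repeated. The two terms omitting a copy of $g_k$ cancel, and the terms
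omitting $g_j$ with $j<k$ belong to $D_{k-1}$. Therefore
$\sum_{j>k}\partial^j\Theta\in D_{k-1}$. We conclude that
$\Omega+d\Theta\in D_{k-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:four}}

The next lemma is the reason that $\alpha$ was given a two-dimensional kernel.

\begin{lem}
\label{lem:lambda}
The class of $\lambda$ is not in the image of
$\alpha:H^1(H,A)\to H^1(H,A^*)$.
\end{lem}

\begin{proof}
Suppose that $\lambda=\alpha e+d\rho$ for a $1$-cocycle $e$ with values in $A$
and a $0$-cochain $\rho$ with values in $A^*$. Put $e_h=e(1,h)$ and
$P=Q+\rho(1)$. Then
\begin{equation}
\label{eq:P}
  P(u+v)=P(u)+P(v)+\alpha(u,v),\qquad
  P+hP=\alpha e_h,\qquad e_{hh'}=e_h+he_{h'}.
\end{equation}
The restriction of $P$ to $R$ is linear. As $\dim R=2$, there is a nonzero
$w\in R$ with $P(w)=0$.

For each functional $\xi\in A^*$ that vanishes on $R$, define $s_\xi\in H$ by
$s_\xi u=u+\xi(u)w$. This map preserves $P$, so \eqref{eq:P} gives
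$e_{s_\xi}\in R$. Moreover, $s_\xi$ fixes $R$ pointwise and
$s_\xi s_{\xi'}=s_{\xi+\xi'}$. Thus $\xi\mapsto e_{s_\xi}$ is linear. Choose a
functional $\pi$ on $R$ with $\pi(w)=1$. There is then a vector $p\in A_0$
such that $\pi(e_{s_\xi})=\xi(p)$ for all $\xi$.

Let $h$ belong to the symplectic group of $(A_0,\alpha)$, extended by the
identity on $R$. Then $s_\xi h=h\,s_{\xi\circ h}$, and the last identity of
\eqref{eq:P} gives
$$
  e_{s_\xi}+\xi(e_h)\,w=e_{s_{\xi\circ h}}.
$$
Applying $\pi$ yields $\xi(p+e_h+hp)=0$ for all $\xi$. Hence
$\alpha e_h=\alpha p+h\alpha p$. By \eqref{eq:P}, the function
$P'=P+\alpha p$ is invariant under the symplectic group.

That group acts transitively on the nonzero vectors of $A_0$, so $P'$ takes a
single value $\gamma$ on them. Since $P'$ also satisfies the first identity of
\eqref{eq:P}, we get $\alpha(u,v)=\gamma$ for all linearly independent
$u,v\in A_0$. But $\alpha$ takes both values $0$ and $1$ on pairs of distinct
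coordinate vectors of $A_0$, a contradiction.
\end{proof}

We will use the K\"unneth formula \cite[Chapters 2--3]{Eve91} in the following
form. If $U$ is a finite-dimensional representation of $G=\F\times H$ over
$\F$ on which the first factor acts trivially, then each class in $H^k(G,U)$
has a unique expansion
\begin{equation}
\label{eq:kunneth}
  \sum_{i=0}^k[\tau]^{k-i}\cup\kappa_i,\qquad \kappa_i\in H^i(H,U).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:four}]
If the functions $F_j$ exist, then Lemma \ref{lem:norm} provides a $V$-valued
$2$-cochain $(X,Y)$ with $dX=0$ and $dY=\omega$. By \eqref{eq:V}, both $X$ and
$$
  Y':=Y+t_0\,\alpha X
$$
are equivariant for the actions on $A$ and $A^*$ in which the factor $\F$ acts
trivially. We have $dY'=\omega+\tau\cup\alpha X$. By \eqref{eq:omega}, this
means that
$$
  [\tau]^2\cup[\lambda]+[\tau]\cup[\mu]=[\tau]\cup\alpha[X]
  \qquad\text{in }H^3(G,A^*).
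$$
Expand $[X]\in H^2(G,A)$ as in \eqref{eq:kunneth} and compare the coefficients
of $[\tau]^2$. This gives $[\lambda]=\alpha\kappa_1$ with
$\kappa_1\in H^1(H,A)$, contrary to Lemma \ref{lem:lambda}.
\end{proof}

The proof of Theorem \ref{thm:main} is now complete.

\section{Discussion}
\label{sec:disc}

\subsection{Finite dependence}

The output of a two-round quantum algorithm is finitely dependent: its
restrictions to sets at distance greater than four are independent. Its law on
a set also depends only on the inputs near that set. Akbari et al.\
\cite{ACD25}, extending the colorings of Holroyd and Liggett \cite{HL16},
showed that every LCL of classical complexity $O(\log^* n)$ has solutions of
this kind. Theorem \ref{thm:main} shows that the converse is false. Finite
dependence does not even imply classical complexity $n^{o(1)}$. As in
\cite{RvH14}, independence at a distance gives no control on the structure
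that appears under conditioning.

\subsection{Cohomology and nonlocality}

Cohomology has been used before to exclude classical explanations of quantum
measurements; see \cite{ORBR17}. The cocycle $\omega$ is modeled on the
degree-three obstruction attached to symmetries of fusion categories
\cite{ENO10}, although no result of that theory enters the proof. Proposition
\ref{prop:four} may be read as a Bell inequality for four players, each of
whom sees the relative frames of three of the four regions. Its useful feature
is that the winning condition is a sum of checks of bounded size.

\subsection{The exponent}

By Theorems \ref{thm:sqrt} and \ref{thm:main}, the largest exponent in the
classical complexity of an LCL with a constant-round quantum algorithm lies
between $1/3$ and $1/2$. We do not determine it. Our exponent reflects the
three dimensions in which four regions meet at a point. We also do not know
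whether a growing separation occurs for familiar problems such as coloring.

\end{document}
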